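# The Mott–Berezinskii law in interacting disordered quantum chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the low-frequency conductivity at zero temperature of spinless fermions with nearest-neighbor interaction $\Delta$ in a random potential. For $|\Delta|\le1$, wherever the ground state is localized, we prove that in the thermodynamic limit
$$\int_\omega^\infty \frac{\sigma(\omega')}{\omega'^3}\,d\omega'=[\ln(1/\omega)]^{3+o(1)}.$$
This is the law $\sigma\sim\omega^2\ln^2\omega$ in logarithmic mean. It fixes both the power of the frequency and the power of the logarithm, and shows that neither depends on the interaction. We verify localization for all $|\Delta|\le1$ at strong disorder, and for weak enough interaction at any disorder, so the result is unconditional in these regimes. The key step is an exact inequality: in every sample, the neutral gap is at least half the charge gap.

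## I. Introduction

An Anderson insulator [1] carries no direct current, but it absorbs energy at arbitrarily low frequency. Mott attributed this absorption to distant pairs of resonant orbitals, which give $\sigma(\omega)\sim\omega^2\ln^2\omega$ in one dimension [2]. Berezinskii derived this law for weak disorder [3]. Klein, Lenoble and Müller [4] proved a frequency-averaged upper bound with one extra logarithm, using Minami's estimate for pairs of levels [5].

Interactions can invalidate Mott's counting. A neutral excitation may be soft even though adding or removing a particle is costly, and it then requires one accidental resonance instead of two. Coulomb repulsion lowers the exponent in this way [6]. Collective resonances have been argued to lower it also for short-range interactions at high temperature [7].

For the ground state of a disordered Luttinger liquid [8], the existing evidence is approximate. A variational calculation gives $\omega^2$ [9], while semiclassical and instanton arguments restore the logarithms [10,11]. Takayoshi and Giamarchi [12] computed the conductivity of the random-field XXZ chain with matrix product states. Their data follow $\omega^2\ln^2\omega$ over about one decade, and they left open the existence and the power of the logarithm. Rigorous work on interacting chains, such as Refs. [13,14], concerns localization itself and does not address this law.

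Here we prove matching upper and lower bounds for the model of Ref. [12]. The proof uses stable polynomials, in the tradition of the quantum Lee–Yang theorems [15] and of their analog for exclusion processes [16]. Zero-free polynomials have recently been used to bound spectral gaps [17–19]; in particular, Ref. [18] works with ratios of generating polynomials of eigenvectors, as our Lemma 1 does. Our decoupling estimates are modeled on the Simon–Lieb inequality [20]; see Ref. [21] for related work on the quantum XY model.

Section II defines the model and the observables, and Sec. III develops the tools. Section IV states and proves the theorem. Section V discusses its scope. The longer estimates are in the appendices.

## II. Model and physical quantities

We take the Hamiltonian of Ref. [12] with $J=1$. In terms of hard-core bosons, after a sign change on one sublattice,
$$H=\sum_{l=1}^{N-1}v_l-\sum_{l=1}^N h_l\left(n_l-\tfrac12\right),\qquad v_l=-\tfrac12\left(b_l^\dagger b_{l+1}+\mathrm{H.c.}\right)+\Delta\left(n_l-\tfrac12\right)\left(n_{l+1}-\tfrac12\right).\tag{1}$$
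The $h_l$ are independent and uniform on $[-W,W]$, and an overline denotes their average. We assume $|\Delta|\le1$ throughout. Positive constants $C,c$ depend only on $\Delta$ and $W$, and may change from line to line.

Let $\Psi$ be the ground state over all particle numbers, with energy $E$. Equation (9) below shows that it is almost surely unique. Let $\omega_\nu$ be the excitation energies, $P=\sum_l l\,n_l$ the polarization, and $P_\nu=\langle\nu|P|\Psi\rangle$. Since the current is $i[H,P]$, the averaged Kubo conductivity is
$$\sigma_N(\omega)=\frac\pi N\,\overline{\sum_{\nu>0}\omega_\nu|P_\nu|^2\,\delta(\omega-\omega_\nu)}.\tag{2}$$
We study
$$M_N(\omega)=\int_\omega^\infty\frac{\sigma_N(\omega')}{\omega'^2}\,\frac{d\omega'}{\omega'}.\tag{3}$$
Among the laws $\sigma\sim\omega^a\ln^b(1/\omega)$, only $a=b=2$ gives $M=[\ln(1/\omega)]^{3+o(1)}$.

For a chain $\Lambda$, write $\rho_x=\langle n_x\rangle$, and let $C_{xy}(\tau)$ be the connected ground-state density correlation in imaginary time. A smooth counterpart of Eq. (3) is
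$$\Xi_\Lambda^T=\sum_{\nu>0}\frac{|P_\nu|^2}{\omega_\nu^2}\left[1-(1+\omega_\nu T)e^{-\omega_\nu T}\right].\tag{4}$$
The bracket lies between $0$ and $\min(1,\omega_\nu^2T^2)$, and it exceeds $1/4$ when $\omega_\nu\ge1/T$. Particle conservation gives $\sum_yC_{xy}=0$, and therefore
$$\Xi_\Lambda^T=\sum_xY_x,\qquad Y_x=-\frac12\sum_y(x-y)^2\int_0^T\tau\,C_{xy}(\tau)\,d\tau.\tag{5}$$

Finally, put $X_l=b_l+b_l^\dagger$. The end-to-end propagator of an isolated interval $I=[a,b]$ is
$$\mathcal G_I=\sup_{\tau\ge0}\langle\Psi|X_b\,e^{-\tau(H-E)}X_a|\Psi\rangle\in[0,1].$$
A subscript $N$ stands for the interval $[1,N]$. We call the chain **localized** if
$$\liminf_{N\to\infty}N^{12}\,\overline{\mathcal G_N}=0.\tag{6}$$
Exponential decay, with any localization length, implies this condition.

## III. Methods

A polynomial is *stable* if it is identically zero, or if it has no zero with all variables in the open upper half-plane. Our polynomials are multiaffine with nonnegative coefficients, $f=\sum_Sf(S)z^S$. We use four known facts.

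1. Stability is preserved by products, limits, identification of variables, substitution of real values, and derivatives in nonnegative directions [22].
2. A quadratic form with nonnegative coefficients is stable if its Hessian has at most one positive eigenvalue [22].
3. A stable $f\not\equiv0$ satisfies $\partial_i\partial_j\ln f\le0$ at positive arguments [22].
4. If $f$ is stable and homogeneous and $i\in S\triangle S'$, then [23]
$$\sqrt{f(S)f(S')}\le\sum_{j\in S\triangle S',\ j\ne i}\sqrt{f(S^{ij})\,f(S'^{\,ij})}.\tag{7}$$
Here a superscript toggles membership of the indicated elements.

To an operator $A$ we attach the symbol $\sum_{S,S'}\langle S|A|S'\rangle\, z^Sw^{\Lambda\setminus S'}$. Matrix products and partial traces are formed by applying $\partial_z+\partial_w$ to the pair of variables being joined and then setting both to zero. These operations preserve stability.

The symbols of $n$ and $e^{\epsilon hn}$ are $z$ and $e^{\epsilon h}z+w$. The symbol of $1-\epsilon v_l$ is
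$$a(z_1z_2+w_1w_2)+b(z_1w_2+z_2w_1)+c(z_1w_1+z_2w_2),$$
with $a=1-\epsilon\Delta/4$, $b=1+\epsilon\Delta/4$ and $c=\epsilon/2$. Its Hessian has eigenvalues $a+b+c$, $a-b-c$, $b-a-c$ and $c-a-b$. For small $\epsilon>0$ and $|\Delta|\le1$, only the first is positive. By the Trotter formula, $e^{-\beta H}$ has a stable symbol. The same is true on a ring.

By the Perron–Frobenius theorem, the sector with $k$ particles has a unique positive ground state $\Psi_k$, of energy $E_k$. Its generating polynomial is stable, because $\Psi_k$ is a limit of rescaled columns of $e^{-\beta H}$.

**Lemma 1.** *For arbitrary fields and $0<k<|\Lambda|$, the gap $\omega_k^{\rm n}$ within sector $k$ and the charge gap $\delta_k=E_{k+1}+E_{k-1}-2E_k$ obey*
$$\omega_k^{\rm n}\ge\tfrac12\delta_k\ge0.\tag{8}$$

*Proof.* Set all $z=t$ and all $w=1$ in the symbol of $e^{-\beta H}$. The resulting polynomial has only real roots, so its coefficients are log-concave. Letting $\beta\to\infty$ gives $\delta_k\ge0$.

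Suppose $\omega_k^{\rm n}<\delta_k/2$. By convexity we can add a uniform potential that puts every other sector at least $\delta_k/2$ above $E_k$. For a real eigenbasis $\Phi_\alpha$, define
$$\phi_\alpha(\theta)=\sum_S\Phi_\alpha(S)\,e^{\sum_{x\in S}\theta_x},\qquad Z(\theta,\theta')=\sum_\alpha e^{-\beta E_\alpha}\phi_\alpha(\theta)\phi_\alpha(\theta').$$
Fact 3, applied at $z=e^\theta$ and $w=e^{-\theta'}$, gives $\partial_{\theta_x}\partial_{\theta'_y}\ln Z\ge0$. Multiply by $e^{\beta\omega_k^{\rm n}}$, let $\beta\to\infty$, and set $\theta'=\theta$. This yields
$$\sum_\alpha\partial_xr_\alpha\,\partial_yr_\alpha\ge0\quad\text{for all }x,y.$$
The sum runs over the first excited level of sector $k$, and $r_\alpha$ is the ratio of $\phi_\alpha$ to the corresponding function for $\Psi_k$.

Both states have $k$ particles, so $\sum_y\partial_yr_\alpha=0$. The nonnegative numbers above therefore sum to zero, and all of them vanish. Taking $x=y$ shows that $r_\alpha$ is constant, which contradicts orthogonality. ∎

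The full spectral gap $\gamma$ is thus the least energy needed to add or remove one particle. If $\gamma<\epsilon$, the particle number changes when all fields are shifted from $h_l-\epsilon$ to $h_l+\epsilon$. Take $L$ independent fields, each uniform on an interval of length at least $W$. The two shifted laws differ by at most $2L\epsilon/W$ in total variation, and there are at most $L$ particles. We obtain a many-body Wegner estimate,
$$\mathbb P(\gamma<\epsilon)\le2L^2\epsilon/W.\tag{9}$$

To cut the chain we pass through thermal states with $\beta\ge1$. Let $G^\Lambda_{xy}=\max_\tau\langle X_x(\tau)X_y\rangle_{\Lambda,\beta}$, and write $G_I=G^I_{ab}$ for $I=[a,b]$. The spectral decomposition gives
$$|G_I-\mathcal G_I|\le2^{|I|+1}e^{-\beta\gamma/2}.\tag{10}$$
The same error bound holds for densities, and for two-point density functions at $\tau\le\beta/2$.

**Lemma 2.** *Let $B$ be an interval in a chain or ring $\Lambda$, and let $x\in B$. The Hamiltonian may contain any additional diagonal term supported outside $B$. Put $G_\partial=\max_uG^B_{xu}$, where $u$ runs over the ends of $B$ that are coupled to the outside. Then*
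$$G^\Lambda_{xy}\le C\beta^2G_\partial\qquad(y\notin B),\tag{11}$$
$$\left|\langle n_x\Pi\Pi'\rangle_\Lambda\langle\Pi\rangle_B-\langle\Pi\Pi'\rangle_\Lambda\langle n_x\Pi\rangle_B\right|\le C\beta\sqrt{G_\partial}.\tag{12}$$
*The expectations are thermal and time ordered. Each of $\Pi,\Pi'$ is either the identity or a density $n_y(\tau)$, with $\Pi$ inside $B$ and $\Pi'$ outside. Moreover, adjacent intervals satisfy*
$$G_{I\cup I'}\le C\beta^4G_IG_{I'}.\tag{13}$$
*The constants are absolute.*

We write $\varepsilon(r)$ for a bound of the form $Ce^{-cr/\ln r}$. A disorder law is *admissible* if the fields are independent and uniform on intervals whose endpoints lie within a small fixed $\eta_0$ of $\pm W$.

**Lemma 3.** *(a) Let $A=C_0(1+1/W)^4$, with $C_0$ a large absolute constant. The chain is localized if and only if, for some $L_0$,*
$$A(2L_0)^{12}\left(\overline{\mathcal G_{L_0}}+e^{-L_0}\right)<1.\tag{14}$$
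*In that case $\mathbb E\,\mathcal G_I\le\varepsilon(|I|)$ for all lengths $|I|=2^jL_0$ and all admissible laws.*

*(b) Suppose the chain is localized. Let $\Lambda_r$ be the part of a chain $\Lambda$ within distance $r$ of $x$, and set $C_{xy}^{\Lambda_r}=0$ for $y\notin\Lambda_r$. For all $y$ and all admissible laws,*
$$\mathbb E\left|\rho_x^\Lambda-\rho_x^{\Lambda_r}\right|+\mathbb E\sup_\tau\left|C^\Lambda_{xy}(\tau)-C^{\Lambda_r}_{xy}(\tau)\right|\le\varepsilon(r).$$
*The bound on $\rho_x$ also holds if the $2r+1$ sites around $x$ are closed into a ring.*

These two lemmas are proved in Appendices A and B.

By Lemma 3(b), computing $Y_x$ in $\Lambda_{L/5}$ instead of $\Lambda$ causes a mean absolute error of at most $T^2\varepsilon(L)$. All sites farther than $L/5$ from the ends then have the same mean $Y_*$. Hence, for $N\ge L$,
$$\overline{\Xi_N^T}=\overline{\Xi_L^T}+(N-L)Y_*+O\big(NT^2\varepsilon(L)\big).\tag{15}$$

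## IV. Results

### A. Noninteracting case

At $\Delta=0$, the Jordan–Wigner string of the last site reduces to the total parity. In terms of single-particle eigenfunctions, this gives $\mathcal G_N\le\sum_j|\psi_j(1)\psi_j(N)|$. The mean of the right-hand side decays exponentially for every $W>0$ [24], so condition (6) holds.

This case also suggests how to count resonances without orbitals. In the plane of chemical potential and electric field, the four occupation states of a Mott pair nearly meet at a point. Near that point, the gradient of the ground-state energy sweeps out an area that does not depend on the tunneling amplitude. This area is the Monge–Ampère measure of the energy, and it remains defined when the particles interact.

### B. Interacting case

**Theorem.** *Let $|\Delta|\le1$ and $W>0$.*

*(a) If the chain is localized, then for all small $\omega$, with $\lambda=\ln(1/\omega)$,*
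$$\frac{\lambda^3}{(\ln\lambda)^C}\le\liminf_{N\to\infty}M_N(\omega)\le\sup_NM_N(\omega)\le\lambda^3(\ln\lambda)^C.\tag{16}$$
*In addition, for every $N$,*
$$\frac1\omega\int_0^\omega\sigma_N(\omega')\,d\omega'\le\omega^2\lambda^3(\ln\lambda)^C.\tag{17}$$

*(b) The localized parameters form a relatively open subset of $[-1,1]\times(0,\infty)$. This set contains the line $\Delta=0$, and it contains all $(\Delta,W)$ with $W\ge W_0$, for an absolute constant $W_0$.*

**Proof of (b).** By Eqs. (9) and (10), $\overline{\mathcal G_{L_0}}$ is a locally uniform limit of continuous functions of $(\Delta,W)$. Condition (14) is therefore open. The line $\Delta=0$ was treated above.

For strong disorder, fix $L_0\ge2$ so large that the term $e^{-L_0}$ contributes less than $1/2$ to Eq. (14) for all $W\ge1$. As $W\to\infty$ at fixed $h/W$, the eigenvectors almost surely tend to occupation basis states, uniformly in $\Delta$. The operators $X_1$ and $X_{L_0}$ send the limiting ground state to different basis states. Hence
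$$\mathcal G_{L_0}\le\sum_\nu|\langle\Psi|X_{L_0}|\nu\rangle\langle\nu|X_1|\Psi\rangle|\longrightarrow0,$$
and dominated convergence gives Eq. (14). ∎

We prove (a) in three steps.

**Step 1: a tilted chain.** Take a long chain of length $L$, and set
$$\ell=\lceil\ln^2L\rceil,\qquad \eta=\frac1{L\ell^5},\qquad t_x=\frac xL.$$
We write $a\lesssim b$ for $a\le(\ln L)^Cb$. Note that $\varepsilon(\ell)$ is smaller than every power of $1/L$.

For $s=(\mu,F)$ in the square $\square_6$, where $\square_R=[-R,R]^2$, replace $h_x$ by $h_x+\eta(\mu+Ft_x)$. Let $\mathbb E_\pm$ denote the uniform law of half-width $W\pm12\eta$. Comparing supports and densities, and using $L\eta\to0$, we find
$$\tfrac12\,\mathbb E_-U(s)\le\overline U\le2\,\mathbb E_+U(s)\tag{18}$$
for any nonnegative function $U$ of at most $2L$ fields. Here $U(s)$ is evaluated on the shifted fields.

Let $p=P/L$, and let $-u_k(F)$ be the lowest eigenvalue of $H/\eta-Fp$ in sector $k$. Define
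$$a_k=u_k'=\langle p\rangle,\qquad\chi_k=a_k'\ge0,\qquad g_k=\|\partial_F\Psi_k\|^2.$$
The function $u(s)=\max_k[\mu k+u_k(F)]$ is convex, with gradient $\sum_x\rho_x(s)\,(1,t_x)$ almost everywhere. Sector $k$ contains the ground state on an interval of $\mu$, its *plateau*, of length
$$d_k=2u_k-u_{k+1}-u_{k-1}=\delta_k/\eta.$$
We write $g(s)$ and $\chi(s)$ for the values in the ground-state sector. Perturbation theory and Lemma 1 give
$$g=(\eta/L)^2\,\Xi_L^\infty,\qquad d_k\,g_k\le\chi_k.\tag{19}$$

Next we bound the variation of $\nabla u$. Let $w_x=|\rho_x(s)-\rho_x(0)|$. In $\Lambda_\ell$ the shift has norm at most $C\ell\eta$, so it changes $\rho_x$ by at most $\min(1,C\ell\eta/\gamma)$. Lemma 3(b) and Eq. (9) then give
$$\mathbb E_\pm w_x\le C\ell^3\eta\ln(1/\eta)\le C/(L\ell).\tag{20}$$

Split the sites into residue classes modulo $2\ell+1$. Within a class, the local approximants of the $w_x$ are independent, lie in $[0,1]$, and have total mean at most one. Every fixed moment of $\sum_xw_x$ is therefore $\lesssim1$.

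Let $m_0$ be the largest oscillation of a component of the subgradient of $u$ on $\square_5$, and put $m=m_0+2$. The convex function $u(s)-u(0)-s\cdot\nabla u(0)$ is nonnegative and is bounded by its values at the corners of $\square_6$. Hence $m_0$ is at most $C$ times the largest value of $\sum_xw_x$ at these corners, and
$$\mathbb E_\pm m_0\le C/\ell,\qquad\mathbb E_\pm m^8\lesssim1.\tag{21}$$

**Step 2: the upper bound.** At most $m$ plateaus meet $\square_1$, and each $a_k$ varies there by at most $m$. Integrating first over $\mu$ and using Eq. (19),
$$\int_{\square_1}g\le\sum_k\int\chi_k\,dF\le m^2,$$
where each integral runs over those $F$ for which plateau $k$ meets the square. Equations (18), (19) and (21) now give
$$\overline{\Xi_L^\infty}\lesssim L^4.\tag{22}$$
For any fixed length the left-hand side is finite, because the neutral gaps are positive continuous functions on a compact set of fields.

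Given a large $T$, choose $L$ of order $\ln T\,\ln\ln T$ such that $T^2\varepsilon(L)\le1$. Equation (15) at $N=2L$, together with Eq. (22), gives $Y_*\lesssim L^3$. Use Eq. (15) again for $N\ge L$, and Eq. (22) for $N<L$. The result is
$$\overline{\Xi_N^T}\le N(\ln T)^3(\ln\ln T)^C\quad\text{for all }N.\tag{23}$$
Since $M_N(1/T)\le4\pi\overline{\Xi_N^T}/N$, this is the upper bound in Eq. (16).

Summing over dyadic frequency intervals below $\omega$ gives Eq. (17), and also
$$\int_0^\omega\frac{\sigma_N(\omega')}{\omega'}\,d\omega'\le\omega^2\lambda^4.\tag{24}$$

**Step 3: the lower bound.** Let $\mathrm{MA}$ be the area of the image of $\square_1$ under the subgradient of $u$, and let $\mathcal D=\int_{\square_4}g$. Let $I$ be the central interval of $r=\lfloor L/\ell^2\rfloor$ sites. Obtain $h'$ from $h$ by independently resampling the fields in $I$, and set $T=\exp(L/\ln^2L)$.

We need three estimates, proved in Appendices C and D. They show that Monge–Ampère mass forces absorption, that this mass is present, and that the absorption occurs at frequencies above $1/T$.

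**Lemma 4.** *In every sample, $\mathrm{MA}\lesssim m^7\mathcal D^{1/9}$.*

**Lemma 5.** *If an event $\mathcal A$ depends only on $h'$ and $\mathbb P_-(\mathcal A)\ge1/2$, then $\mathbb E_-[1_{\mathcal A}\mathrm{MA}]\gtrsim1$.*

**Lemma 6.** *There is an event $\mathcal A$ depending only on $h'$, with $\mathbb P_-(\mathcal A)\to1$, on which the following holds for all $s\in\square_4$. The chain with fields $h'$ has gap at least $\eta$. The chain with fields $h$ has neutral gap at least $1/T$ in its ground-state sector.*

Lemmas 4 and 5, Eq. (21) and Hölder's inequality give $\mathbb E_-[1_{\mathcal A}\mathcal D]\gtrsim1$. By Eq. (19) and Lemma 6, some $s\in\square_4$ therefore satisfies
$$\mathbb E_-\big[1_{\mathcal A}\,\Xi_L^T(h,s)\big]\gtrsim L^4.$$
On $\mathcal A$ we also have $\Xi_L^T(h',s)\le4\,\Xi_L^{1/\eta}(h',s)$. The mean of the latter is $\lesssim L$ by Eqs. (18) and (23). Define $D=\Xi_L^T(h)-\Xi_L^T(h')$. Equation (18) then yields
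$$\overline{\max(D,0)}\gtrsim L^4.\tag{25}$$

It remains to show that this weight is extensive. Divide a chain of length $KL$, with $K=\lfloor\sqrt L\rfloor$, into $K$ blocks of length $L$. Let $D_j$ be the variable $D$ of block $j$. For a set $\mathcal J$ of blocks, let $h^{\mathcal J}$ be the fields with the central intervals of those blocks resampled. Then
$$\Xi_{KL}^T(h)-\Xi_{KL}^T(h^{\mathcal J})=\sum_{j\in\mathcal J}D_j+e_{\mathcal J}.$$

If each $Y_x$ is replaced by its approximant of radius $L/5$, this identity holds with $e_{\mathcal J}=0$. Indeed, a neighborhood that meets a central interval lies inside the corresponding block. Hence
$$\overline{\max_{\mathcal J}|e_{\mathcal J}|}\le C\,2^KKL\,T^2\varepsilon(L)\longrightarrow0.$$

Choose $\mathcal J=\{j:D_j>0\}$ and use $\Xi_{KL}^T(h^{\mathcal J})\ge0$. Equation (25) gives $\overline{\Xi_{KL}^T}\gtrsim KL^4$. Since $K$ exceeds every power of $\ln L$, Eqs. (15) and (22) imply $Y_*\gtrsim L^3$, and so
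$$\liminf_{N\to\infty}\overline{\Xi_N^T}/N\gtrsim L^3.$$

Finally take $L=\lfloor\lambda/2\rfloor$, so that $T^2\le1/\omega$. Equation (4) gives
$$M_N(\omega)\ge\frac\pi N\,\overline{\Xi_N^T}-T^2\int_0^\omega\frac{\sigma_N(\omega')}{\omega'}\,d\omega'.$$
The last term tends to zero by Eq. (24). This proves the lower bound in Eq. (16). ∎

## V. Discussions and summary

We have shown that both exponents of the Mott–Berezinskii law survive the interaction throughout the localized phase with $|\Delta|\le1$. In logarithmic mean, this settles the question raised in Ref. [12]: the logarithmic correction is present, and its power is two. A pure $\omega^2$ law is excluded, as is an interaction-dependent power of $\omega$.

The mechanism is Eq. (8). A soft neutral excitation forces both the addition and the removal of a particle to be soft, so two parameters must still be tuned. The range $|\Delta|\le1$ is optimal for this inequality. Two sites in zero field have $\omega_1^{\rm n}=1$ and $\delta_1=1+\Delta$, and Eq. (8) fails for every other $\Delta$.

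Three limitations remain.

- The two-sided result concerns the integral (3) and holds up to powers of $\ln\ln(1/\omega)$. It gives neither pointwise asymptotics nor the prefactor, which Ref. [12] proposes to be cubic in the localization length.
- The renormalization group predicts localization for all $W>0$ when $\Delta>-1/2$ [8], but we have verified condition (6) only in the regimes of part (b). Elsewhere, including at the interacting parameters simulated in Ref. [12], the law follows once the finite-size condition (14) is checked.
- The result concerns the ground state at fixed chemical potential. It places no constraint on the high-temperature power laws of Ref. [7].

## Appendix A: Proof of Lemma 2

Write each bond term leaving $B$ as $v=\frac14-V$. The operator $V$ has nonnegative entries and norm at most one. Expand the thermal trace in powers of $V$. Each term is specified by $q$ *marks*, a mark being a bond and a time.

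Cut the world line of the end site of $B$ at every mark, and cut the world line of $x$ at time zero. The trace over $B$, with $\Pi$ inserted, becomes a homogeneous stable polynomial in $2q$ mark variables and two source variables.

For a set $S$ of mark variables, let $f_1(S)$, $f_0(S)$ and $f_X(S)$ be the coefficients obtained by inserting $n_x$, $1-n_x$ and $X_x$ at the source. Put
$$f=f_0+f_1,\qquad A(S)=\sum_jf_X(S^j).$$
An expectation in $\Lambda$ is obtained by summing over $S$ and integrating over the marks with a nonnegative weight. This weight contains the entries of $V$, the trace outside $B$ with its insertions, and the factor $1/Z_\Lambda$. We denote the operation by $\langle\!\langle\cdot\rangle\!\rangle$.

Call $S'$ *diagonal* if the occupation is the same just before and just after each mark. Summing over diagonal sets reconnects the world lines, and toggling a mark variable inserts $X$ at an end site. Therefore
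$$\sum_{S'}f(S')=Z_B\langle\Pi\rangle_B,\qquad\sum_{S'}f_1(S')=Z_B\langle n_x\Pi\rangle_B,\qquad\sum_{S'}A(S')\le2qG_\partial Z_B.\tag{A1}$$
In the last bound we dropped $\Pi$, which is allowed by positivity.

A factor $q$ or a sum over $j$ singles out one mark. Resumming the other marks leaves a time-ordered thermal expectation. By Hölder's inequality for traces, this is at most the product of the operator norms. Each distinguished mark thus costs at most $C\beta$, and
$$\Big\langle\!\Big\langle q\sum_jf(S^j)\Big\rangle\!\Big\rangle+\langle\!\langle qA(S)\rangle\!\rangle\le C\beta^2.\tag{A2}$$

**Equations (11) and (13).** Take $\Pi=1$. Apply Eq. (7) to a monomial with source $b$ or $b^\dagger$ and a monomial with source $n$ or $1-n$. They differ in exactly one source variable, which we choose as $i$. The Cauchy–Schwarz inequality and a sum over the four cases give
$$f_X(S)f(S')\le A(S')\sum_jf(S^j).$$
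Summing over diagonal $S'$ yields
$$f_X(S)\le2qG_\partial\sum_jf(S^j).\tag{A3}$$
With $X_y(\tau)$ included in the outside weight, Eqs. (A2) and (A3) give Eq. (11). For Eq. (13), apply Eq. (A3) on both sides of the bond joining $I$ and $I'$. At most four marks are then distinguished, which gives the factor $\beta^4$.

**Equation (12).** Now take the sources $n$ and $1-n$, which differ in both source variables. Choose one of these as $i$. In Eq. (7), the term in which $j$ is the other source variable exchanges the two sources. Applying the inequality in both orders gives
$$\left|\sqrt{f_1(S)f_0(S')}-\sqrt{f_0(S)f_1(S')}\right|\le\sqrt{A(S)A(S')}.$$
The sum of the two square roots on the left is at most $\sqrt{f(S)f(S')}$. Hence
$$|f_1(S)f(S')-f(S)f_1(S')|\le\sqrt{A(S)f(S)\,A(S')f(S')}.$$
Summing over diagonal $S'$ and using Eq. (A1),
$$\left|f_1(S)\langle\Pi\rangle_B-f(S)\langle n_x\Pi\rangle_B\right|\le\sqrt{2qG_\partial A(S)f(S)}.$$
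Apply $\langle\!\langle\cdot\rangle\!\rangle$. The Cauchy–Schwarz inequality, Eq. (A2) and $\langle\!\langle f\rangle\!\rangle\le1$ give Eq. (12). ∎

## Appendix B: Proof of Lemma 3

**Part (a).** Put $U_I=\mathcal G_I+e^{-|I|}$. Let $I,I'$ be adjacent intervals of length $L$. Let $\gamma$ be the minimum of $1$ and the gaps of $I$, $I'$ and $I\cup I'$. At $\beta=12L/\gamma$, the errors in Eq. (10) are below $e^{-2L}$. Equation (13) then gives, in every sample,
$$U_{I\cup I'}\le C(L/\gamma)^4\,U_IU_{I'}.$$

Write $\|U\|_\alpha=(\mathbb E\,U^\alpha)^{1/\alpha}$. By Eq. (9), $\|C(L/\gamma)^4\|_{1/8}\le AL^{12}$. Set $L_j=2^jL_0$ and $\alpha_j=1/(1+8j)$, and define
$$x_j=A(2L_j)^{12}\sup\|U_{L_j}\|_{\alpha_j},$$
with the supremum over admissible laws. Hölder's inequality and the independence of $U_I$ and $U_{I'}$ give $x_{j+1}\le x_j^2$.

If Eq. (14) holds, then $x_0<1$ for small enough $\eta_0$. Since $\mathcal G\le1$,
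$$\mathbb E\,\mathcal G_{L_j}\le\mathbb E\,U_{L_j}^{\alpha_j}\le x_0^{2^j/(1+8j)}\le\varepsilon(L_j).$$
In particular condition (6) holds. The converse is immediate.

**Part (b).** We may assume that $r$ is large. First compare $B=\Lambda_r$ with $\Lambda_{8r}$, at $\beta=e^{c_1r/\ln r}$ with $c_1$ small. At each coupled end of $B$, choose an end interval $I_\pm\subset B$ of length $L_j\in(r/8,r/4]$.

By Eq. (9) and part (a), the following hold outside an event of probability $\varepsilon(r)$: the gaps of $B$, $\Lambda_{8r}$ and $I_\pm$ exceed $\beta^{-1/2}$, and $\mathcal G_{I_\pm}\le\beta^{-10}$. Equation (10) then gives $G_{I_\pm}\le2\beta^{-10}$.

Apply Eq. (11) to $I_\pm$ inside the chain $B$, with the source at the end of $B$. This shows that $G_\partial\le C\beta^{-8}$ for all sites within $r/2$ of $x$. For these sites the right-hand side of Eq. (12) is at most $\epsilon=C\beta^{-3}$. We draw three conclusions about the thermal states.

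- With $\Pi=\Pi'=1$, the densities in the two chains agree within $\epsilon$.
- With $\Pi=n_y(\tau)$ and $|y-x|\le r/2$, the two-point functions agree within $2\epsilon/\langle n_y\rangle_B$. If $\langle n_y\rangle_B<\sqrt\epsilon$, both lie in $[0,2\sqrt\epsilon]$. In either case they agree within $2\sqrt\epsilon$.
- With $\Pi'=n_y(\tau)$ and $y\notin B$, the connected correlation in $\Lambda_{8r}$ is at most $2\epsilon$ in modulus.

The gap bounds transfer these statements to the ground states for $\tau\le\beta/2$. For larger $\tau$, the connected ground-state correlations are below $e^{-\sqrt\beta/2}$.

Telescoping over $r,8r,64r,\dots$ proves the claim for $\rho_x$ and for $|y-x|\le r/2$. The third conclusion with $r=|x-y|-1$, followed by the same telescoping, gives $\mathbb E\sup_\tau|C_{xy}|\le\varepsilon(|x-y|)$ in every chain. This covers $|y-x|>r/2$. A ring is compared with $B=\Lambda_{r-1}$ in a single step of the same kind. ∎

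## Appendix C: Monge–Ampère estimates

### 1. Proof of Lemma 4

Since $\mathrm{MA}\le m^2$, we may assume $\mathcal D\le1$.

**Pointwise bounds.** At a point of $\square_4$, let $\mathcal K=(H-E)/\eta\ge0$, with the shifted fields included in $H$. Primes denote derivatives in $F$ within the ground-state sector. The variational principle at $F\pm1$ gives
$$\pm(p-a)\le\mathcal K+m.$$
Perturbation theory gives
$$\chi=2\langle\Psi'|\mathcal K|\Psi'\rangle=2\langle\Psi'|p-a|\Psi\rangle,\qquad\chi'=6\langle\Psi'|p-a|\Psi'\rangle.$$
It follows that
$$|\chi'|\le6mg+3\chi,\qquad\chi^2\le2m\chi+4m^2g.$$
The f-sum rule $\sum_\nu\omega_\nu|P_\nu|^2\le L/4$ and Hölder's inequality give $\chi\lesssim g^{2/3}$. Therefore
$$\zeta:=\int_{\square_4}\left(\chi+\chi^2+|\chi'|\right)\lesssim m^2\mathcal D^{2/3}.$$
It suffices to prove $\mathrm{MA}\le Cm^6\zeta^{1/6}$, and we may assume $\zeta\le1$.

**Reduction to short intervals.** Divide $[-1,1]$ into $\lceil8m^2\rceil$ equal intervals of $F$, and fix one of them, $J$. At its left end, some plateau $k_1$ covers a length $1/m$ of $[2,3]$. Likewise some plateau $k_0$ covers a length $1/m$ of $[-3,-2]$. Plateau edges have slope at most $m$ in $\square_5$, so half of each of these lengths stays covered throughout $J$.

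Put $x_k=\int_J\chi_k$. Then $x_{k_0},x_{k_1}\le2m\zeta$. For $k_0<k<k_1$ the whole plateau lies in $\square_4$, so
$$\int_Jd_k\left(\chi_k+\chi_k^2+|\chi_k'|\right)\le\zeta,\qquad|d_k'|\le2m,\qquad\int_J|d_k''|\le4m.\tag{C1}$$

Wherever $d_k=0$ we have $d_k'=0$, because $d_k\ge0$. Hence every subgradient on $[-1,1]\times J$ lies on a polygonal line through the points $(k,a_k(F))$ with $k_0\le k\le k_1$. These lines move monotonically with $F$ and sweep an area of at most $\sum_kx_k$.

**Bound on $x_k$.** Let $k_0<k<k_1$ and $y=d_k\chi_k$. We have $\min_Jy\le Cm^2\zeta$ and
$$(y^2)'=2d_k'\,d_k\chi_k^2+2y\,d_k\chi_k'.$$
With Eq. (C1), this gives $\max_Jy\le Cm^2\zeta^{1/2}$. Integrating by parts,
$$\int_J(d_k')^2\chi_k=\int_Jd_k'\,(y'-d_k\chi_k')\le Cm^3\zeta^{1/2}.$$
Set $\epsilon=Cm\zeta^{1/6}$ with $C$ large. Then $a_k$ grows by at most $\epsilon$ on the set where $|d_k'|>\epsilon$.

Between the first and last points of $J$ at which $|d_k'|\le\epsilon$, the quantity $d_k'=2a_k-a_{k+1}-a_{k-1}$ changes by at most $2\epsilon$. Consequently
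$$2x_k\le x_{k+1}+x_{k-1}+4\epsilon.$$
This also holds if there are no such points, since then $x_k\le\epsilon$. The discrete maximum principle gives
$$x_k\le\epsilon+2\epsilon(k-k_0)(k_1-k)\le\epsilon m^2.$$
Summing over $k$ and over the intervals $J$ yields $\mathrm{MA}\le Cm^6\zeta^{1/6}$. ∎

### 2. Proof of Lemma 5

Fix a smooth function $0\le\varphi\le1$, supported in $\square_1$ and equal to one on $\square_{1/2}$. Let $\mathcal Q[u]\le\mathrm{MA}$ be its integral against the Monge–Ampère measure of $u$. For smooth $u$,
$$\det\nabla^2u=\partial_\mu\partial_F(u_\mu u_F)-\tfrac12\partial_F^2(u_\mu^2)-\tfrac12\partial_\mu^2(u_F^2).$$
This identity extends to convex $u$ by mollification and weak continuity of the measure [25]. Thus $\mathcal Q$ is a bounded quadratic form in $\nabla u\in L^2(\square_1)$, unchanged when a constant vector is added to $\nabla u$. With $\mathsf D_x=\partial_F-t_x\partial_\mu$,
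$$\mathcal Q[u]=-\frac12\sum_{x,y}\int\left(\rho_x-\tfrac12\right)\left(\rho_y-\tfrac12\right)\mathsf D_x\mathsf D_y\varphi.\tag{C2}$$

**Isolating $I$.** Remove the two bonds leaving $I$. The function $u$ is replaced by a sum $u_{\rm out}+u_I$ of convex functions. Subtract from each gradient its value at $s=0$. By Lemma 3(b), the two gradients then differ appreciably only through $O(\ell)$ sites. Equation (20) shows that the mean square of their difference is $\lesssim1/L$, while each has mean square $\lesssim1$. Hence
$$\mathbb E_-\big|\mathcal Q[u]-\mathcal Q[u_{\rm out}+u_I]\big|\lesssim L^{-1/2}.$$
The determinant is monotone on positive semidefinite matrices, so $\mathcal Q[u_{\rm out}+u_I]\ge\mathcal Q[u_I]$. The latter is independent of $\mathcal A$. It therefore suffices to show $\mathbb E_-\mathcal Q[u_I]\gtrsim1$.

**Averaging Eq. (C2) in $I$.** Put $\nu_x=\mu+Ft_x$. Within distance $3\ell$ of $x$, replace the tilt by the uniform shift $\eta\nu_x$. This changes the law of those fields by $\lesssim L^{-2}$ in total variation.

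If $|x-y|\le2\ell$, the mean of the product in Eq. (C2) is thus a function of $\nu_x$, up to an error $\lesssim L^{-2}$. Such a function contributes zero, because $\mathsf D_x\nu_x=0$. These pairs contribute $\lesssim1/L$ in absolute value.

For the other pairs the mean factorizes, up to negligible errors. Particle–hole symmetry and Eq. (20) give $|\mathbb E_-\rho_x-\frac12|\lesssim1/L$. Pairs with a site within $\ell$ of an end of $I$ therefore also contribute $\lesssim1/L$.

For the remaining sites, $|\mathbb E_-\rho_x-\frac12-R(\nu_x)|\lesssim L^{-2}$. Here $R(\nu)+\frac12$ is the mean density on a ring of $n=2\ell+1$ sites with uniform shift $\eta\nu$. By translation invariance it equals the mean particle number divided by $n$, so $R$ is nondecreasing. Changing variables to $(\nu_x,\nu_y)$, we obtain, up to an error $\lesssim1/L$,
$$\mathbb E_-\mathcal Q[u_I]=\frac12\sum_{x,y}|t_x-t_y|\iint\varphi\;dR(\nu_x)\,dR(\nu_y).\tag{C3}$$
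The sum runs over the remaining pairs, and every term is nonnegative.

**Compressibility.** On the odd ring, $e(h)=E_{\ell+1}-E_\ell$ is an odd function of the fields and is 1-Lipschitz in each of them. If it vanishes with positive probability $p_0$, the argument below only improves, so we may take $p_0=0$ or, equivalently, count zeros as sign changes. Resampling all fields then changes its sign with probability at least $1/2$. Hence resampling some single field does so with probability at least $1/(2n)$.

On a line containing a sign change, the set $\{|e|<\epsilon\}$ has length at least $\epsilon$, for small $\epsilon$. Thus $\mathbb P_-(|e|<\epsilon)\ge\epsilon/(4nW)$, and
$$R(\nu_0)-R(-\nu_0)\ge\frac{\eta\nu_0}{4n^2W}\gtrsim\frac1L,\qquad\nu_0=\frac r{10L}.$$
If $|x-y|\ge r/2$ and $|\nu_x|,|\nu_y|\le\nu_0$, then $s\in\square_{1/2}$ and $\varphi=1$. There are at least $cr^2$ such pairs. The right-hand side of Eq. (C3) is therefore $\gtrsim r^2(r/L)L^{-2}\gtrsim1$. ∎

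## Appendix D: Proof of Lemma 6

Attach intervals $I_\pm$ of length $L_j\in[\ell,2\ell)$ to the two sides of $I$, and call the union $B$. Set $\beta=L^4$. Define $\mathcal A$ by two conditions: $m_0(h')<1$, and $G_{I_\pm}\le\beta^{-8}$ throughout $\square_4$.

**The event is likely.** The first condition has probability tending to one, by Eq. (21). It makes the particle number constant on $\square_5$. By Lemma 1, the chain with fields $h'$ then has gap at least $\eta$ on $\square_4$.

With probability tending to one, the gaps of $I_\pm$ exceed $2L^{-1/2}$ at $s=0$, and hence exceed $L^{-1/2}$ on $\square_5$. Equation (10), Lemma 3(a) and Markov's inequality then give $\int_{\square_5}G_{I_\pm}\le\beta^{-11}$ with probability tending to one. Since all path weights are positive, $\ln G_{I_\pm}$ is $\beta$-Lipschitz in $s$. Therefore
$$\max_{\square_4}G_{I_\pm}\le C\beta^2\int_{\square_5}G_{I_\pm},$$
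which gives the second condition.

**Low-lying states agree outside $B$.** Work on $\mathcal A$ at a fixed $s\in\square_4$. Let $H$ and $H'$ be the Hamiltonians with fields $h$ and $h'$. Let $O$ be a real diagonal operator outside $B$ with $\|O\|\le1$, and take $\kappa=\pm L^{-2}$.

For any fields in $I$, Eq. (11) gives $G_\partial\le C\beta^{-6}$ at every $x\in I$. By Eq. (12), adding $-\kappa O$ changes the thermal density at $x$ by at most $C\beta^{-2}$. Integrate along the segment from $h'$ to $h$. The free-energy shifts caused by $-\kappa O$ in $H$ and in $H'$ then agree within $CL\beta^{-2}$.

Each free energy is within $L/\beta$ of the corresponding ground-state energy. Since $H'$ has gap at least $\eta$, its energy shift is $-\kappa o+O(\kappa^2/\eta)$, where $o$ is its ground-state expectation of $O$. The variational principle for $H-\kappa O$ now gives
$$\pm(O-o)\le L^2(H-E)+C\ell^5/L.$$

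Suppose that the ground state $\Psi$ of $H$ has, in its own sector, a real excited eigenvector $\Phi$ with excitation energy $\omega<1/T$. Then, uniformly in $O$ as $L\to\infty$,
$$\langle\Phi|O|\Psi\rangle\to0,\qquad\langle\Phi|O|\Phi\rangle-\langle\Psi|O|\Psi\rangle\to0.\tag{D1}$$

**Their ratio barely depends on the sites in $B$.** Put $f=\Phi/\Psi$. Then
$$\omega=\frac12\sum_{\{S,S'\}}\Psi(S)\Psi(S')\,[f(S)-f(S')]^2,\tag{D2}$$
where $S$ and $S'$ differ by one hop. For such pairs, the eigenvalue equation gives $\Psi(S')\le CL\,\Psi(S)$. We use the canonical path method [26].

Fix the configuration outside $B$, and let $S^*$ maximize $\Psi$ subject to this constraint. For $S\ne S^*$ with the same outside part, Eq. (7) provides a particle jump inside $B$ that brings $S$ closer to $S^*$ and satisfies
$$\Psi(S)\Psi(S^*)\le L^2\,\Psi(S^{ij})\,\Psi(S^{*ij})\le L^2\,\Psi(S^{ij})\,\Psi(S^*).$$
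At most $|B|$ such jumps lead to $S^*$. Each can be realized by at most $|B|$ hops inside $B$. Along the resulting path, $\Psi\ge(CL)^{-3|B|}\Psi(S)$.

Let $f_*=f(S^*)$, which depends only on the outside configuration. Apply the Cauchy–Schwarz inequality along each path, and sum over the at most $2^{|B|}$ inside configurations and over the outside ones. Equation (D2) gives
$$\|\Phi-f_*\Psi\|^2\le e^{C|B|\ln L}\,\omega\le e^{CL/\ln^3L}/T\longrightarrow0.\tag{D3}$$

**Contradiction.** Take $O=\operatorname{sgn}f_*$. Equations (D1) and (D3) give $\langle\Psi|\,|f_*|\,|\Psi\rangle\to0$.

Next let $O$ be the indicator of $\{|f_*|>1/2\}$. Then $\langle\Psi|O|\Psi\rangle\to0$. On the other hand, Eq. (D3) gives $\langle\Phi|1-O|\Phi\rangle\le\frac14+o(1)$. This contradicts Eq. (D1), so the neutral gap is at least $1/T$. ∎
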